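\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\allowdisplaybreaks
\newtheorem{thm}{Theorem}
\newtheorem{prp}{Proposition}[section]
\newtheorem{dfn}[prp]{Definition}
\newtheorem{lmm}[prp]{Lemma}
\newtheorem{cor}[prp]{Corollary}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Pb}{\mathbb{P}}
\newcommand{\Eb}{\mathbb{E}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\tm}{t_{{\rm mix},h}}
\DeclareMathOperator{\Var}{Var}

\title{Exponential transition times and sharp nucleation exponents\\
for the kinetic Ising model with vanishing magnetic field\\
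in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study Glauber dynamics for the Ising model on $\Z^d$, $d\ge2$, at any fixed
subcritical temperature, as a positive magnetic field $h$ tends to zero.
In boxes of diameter of order $1/h$ with minus boundary conditions, which need
not be convex, we prove that the transition from the metastable state to
equilibrium occurs at an asymptotically exponential time. The logarithm of its
scale is given by the free energy of the critical Wulff droplet. We identify the
law of the process on this scale for every starting measure, with exponentially
small errors. Gaudilli\`ere, Milanesi and Vares had obtained the exponential law
in a planar Wulff shaped box. We also prove that in infinite volume the exponent
of the relaxation time is divided by exactly $d+1$. This was proved by Schonmann
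and Shlosman for $d=2$, and the lower bound was open for $d\ge3$. The proofs use
no contours. They rest on the zero field Wulff construction and on comparisons
with auxiliary models in which the free energy barrier is either removed or made
impassable.
\par\bigskip\noindent
{\it MSC 2020:} primary: 82C20; secondary: 60K35, 60J27, 82C26.
\par\smallskip\noindent
{\it Keywords:} Metastability, Glauber dynamics, exponential law, Wulff droplet,
nucleation and growth, Poincar\'e inequality.
\end{abstract}

\section{Model and results}

\subsection{The kinetic Ising model}
Fix a dimension $d\ge2$ and an inverse temperature $\beta$ larger than the
critical value $\beta_c(d)$. Given a finite set $\Lambda\subset\Z^d$, a boundary
condition $\xi\in\{-1,+1\}^{\Z^d}$ and a field $h$, extend each
$\sigma\in\Omega_\Lambda=\{-1,+1\}^\Lambda$ by $\xi$ outside $\Lambda$ and put
$$
H_{\Lambda,\xi,h}(\sigma)
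=-\frac12\sum_{\substack{\{x,y\}\cap\Lambda\neq\emptyset\\ \|x-y\|_1=1}}\sigma(x)\sigma(y)
-\frac h2\sum_{x\in\Lambda}\sigma(x).
$$
This is the normalization of \cite{SS,GMV}. The Gibbs measure
$\mu_{\Lambda,\xi,h}$ is proportional to $e^{-\beta H_{\Lambda,\xi,h}}$. We write
$\mu_-$ and $\mu_+$ for the two pure phases at $h=0$, and
$m^*=\mu_+(\sigma(0))>0$.

Let $\sigma^x$ be $\sigma$ with the spin at $x$ reversed, and
$\nabla_xf(\sigma)=f(\sigma^x)-f(\sigma)$. A Glauber dynamics is a Markov
process, reversible for $\mu_{\Lambda,\xi,h}$, with generator
$$
\cL f(\sigma)=\sum_{x\in\Lambda}w(\sigma,\sigma^x)\nabla_xf(\sigma),
\qquad 0<w_{\min}\le w(\sigma,\sigma^x)\le w_{\max},
$$
where $w_{\min}$ and $w_{\max}$ do not depend on $h\in(0,1]$. Some statements
require more. We call the rates {\it attractive} if $w(\sigma,\sigma^x)$ is a
function of $h$ and of the spins at $x$ and its neighbours, the same for all $x$,
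which is nondecreasing in the neighbouring spins when $\sigma(x)=-1$ and
nonincreasing when $\sigma(x)=+1$. The heat bath and Metropolis rates are
attractive. With attractive rates, one family of marked Poisson clocks drives the
dynamics in all domains, $\Z^d$ included, and preserves the order of initial and
boundary conditions. We refer to this as the basic coupling.

\subsection{Metastability in a vanishing field}
Let $W$ be the Wulff shape of unit volume and $w_\beta$ its surface free energy
(see Section~\ref{s:wulff}). A droplet $BW/h$ of plus phase inside the minus
phase has a weight close to $e^{-v\phi(B)}$, where
$$
v=v(h)=\frac{\beta}{h^{d-1}},\qquad \phi(B)=w_\beta B^{d-1}-m^*B^d .
$$
The function $\phi$ increases up to a critical size $B_c$, then decreases and
changes sign at $B_0$. We call $A$ its maximum:
$$
B_c=\frac{(d-1)w_\beta}{d\,m^*},\qquad B_0=\frac{w_\beta}{m^*},\qquad
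A=\phi(B_c)=\Bigl(\frac{w_\beta}{d}\Bigr)^{d}\Bigl(\frac{d-1}{m^*}\Bigr)^{d-1}.
$$
One therefore expects the minus phase to survive for a time $e^{Av}$ in a box of
diameter of order $1/h$. In $\Z^d$, a droplet that reaches the origin by time $t$
may be born anywhere in a space-time region of size about $t^{d+1}$, and the
predicted time becomes $e^{Av/(d+1)}$.

In infinite volume, Schonmann \cite{Sch} showed in all dimensions that the
logarithm of the relaxation time is of order $h^{1-d}$, as Aizenman and Lebowitz
\cite{AL} had predicted. Schonmann and Shlosman \cite{SS} found the exact constant
for $d=2$. Bodineau, Graham and Wouts \cite{BGW} extended the upper bound to
$d\ge3$, under technical assumptions on $\beta$, and left the matching lower bound
open.

These results do not describe the process on the time scale of the transition.
Such a description was obtained by Gaudilli\`ere, Milanesi and Vares \cite{GMV},
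with the help of \cite{BGM}. For $d=2$, in the box $(B_{\max}W/h)\cap\Z^2$ with
$B_{\max}>2B_c$ and minus boundary conditions, they proved that the transition
time divided by the mixing time is asymptotically exponential, that earlier time
averages are those of a restricted ensemble, and that the system is at
equilibrium afterwards. Their proof uses contours, skeletons and Bonnesen's
inequality, which are planar tools. For $d\ge3$, the sharp results that we know of
concern the different regime where $h$ is fixed and $\beta\to\infty$; see
\cite{BC,CM}.

We prove here both the exponential law and the exact infinite volume constant, for
all $d\ge2$ and all $\beta>\beta_c(d)$.

\subsection{A pathwise description in any dimension}
For $D\subset\R^d$ let $\Lambda(D)=\{x\in\Z^d:hx\in D\}$. Our box is
$$
\Lambda_h=\Lambda(\Gamma+B_{\max}W),
$$
where $B_{\max}>B_0$ and $\Gamma\subset\R^d$ is any nonempty compact connected
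set. Let $X$ be a Glauber dynamics for $\mu=\mu_{\Lambda_h,-,h}$. For a signed
measure $\rho$ we set $\|\rho\|=\max_{\cE}|\rho(\cE)|$, and
$$
\tm=\inf\Bigl\{t\ge0:\max_\sigma\|\Pb_\sigma(X(t)\in\cdot)-\mu\|\le1/e\Bigr\}.
$$
We measure the macroscopic volume of plus phase in a set $\Delta\subset\Z^d$ by
$$
V_\Delta=h^d\sum_{x\in\Delta}u_x,\qquad u_x(\sigma)=\frac{\sigma(x)+m^*}{2m^*}.
$$

\begin{dfn}
We set $\cR=\{V_{\Lambda_h}\le B_c^d\}$ and $\cS=\Omega_{\Lambda_h}\setminus\cR$.
The {\em restricted ensemble} is $\mu_\cR=\mu(\cdot\,|\,\cR)$. Given a sampling
period $\theta$, the {\em transition time} is
$$
T=\min\{k\theta:k\ge1,\ X(k\theta)\in\cS\},
$$
and for a starting measure $\nu$ we write $p_\nu=\Pb_\nu(X(\theta)\in\cR)$.
\end{dfn}

Sampling at period $\theta$ plays the role of the soft killing in \cite{GMV}. It
disregards the brief visits to $\cS$ that are followed by a return to the
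metastable state. As there, and following \cite{CGOV}, we describe the trajectory
before $T$ through its time averages.

\begin{thm}\label{t:box}
For all $d\ge2$, $\beta>\beta_c(d)$, $B_{\max}>B_0$ and $\Gamma$ as above,
$$
\lim_{h\to0}h^{d-1}\ln\tm=\beta A .
$$
Let $\delta>0$ be small enough, $\theta=e^{(A-16\delta)v}$ and
$\Theta=e^{(A-\delta)v}$. There is $h_0>0$ such that the following holds for all
$h<h_0$ and every starting measure $\nu$.
\begin{itemize}
\item[i.] For all $t\ge\theta$, with $p_\nu(t)=p_\nu e^{-t/\tm}$,
$$
\bigl|\Pb_\nu(T>t)-p_\nu(t)\bigr|\le e^{-\delta v},\qquad
\bigl\|\Pb_\nu(X(t)\in\cdot)-p_\nu(t)\mu_\cR-(1-p_\nu(t))\mu\bigr\|\le e^{-\delta v}.
$$
\item[ii.] The law of $(T,X(T))$ is within $e^{-\delta v}$ of the product of the
law of $T$ with $\mu$.
\item[iii.] For each $f:\Omega_{\Lambda_h}\to\R$, with $\Pb_\nu$-probability at
least $1-e^{-\delta v}$,
$$
\biggl|\frac1\Theta\int_t^{t+\Theta}f(X(s))\,ds-\mu_\cR(f)\biggr|
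\le\|f\|_\infty e^{-\delta v}\qquad\text{for all }0\le t\le T-\Theta .
$$
\item[iv.] We have $p_\nu\ge1-e^{-\delta v}$ if $\nu\le e^{\delta v}\mu_\cR$. The
same holds if the rates are attractive and $\nu$ is stochastically dominated by
$\mu_\cR$, for instance if $X$ starts from the all minus configuration. In these
cases $T/\tm$ converges in law to an exponential variable of mean one.
\end{itemize}
\end{thm}

\begin{thm}\label{t:inf}
Let $d\ge2$ and $\beta>\beta_c(d)$. Let $X_\infty$ be the dynamics on $\Z^d$ with
attractive rates, started from the all minus configuration. For every local
observable $f$,
$$
\lim_{h\to0}\Eb\Bigl[f\bigl(X_\infty(e^{\lambda v})\bigr)\Bigr]=
\begin{cases}
\mu_-(f)&\text{if }0<\lambda<A/(d+1),\\
\mu_+(f)&\text{if }\lambda>A/(d+1).
\end{cases}
$$
\end{thm}

\noindent{\bf Comments:}
\begin{itemize}
\item[i.] For $d=2$ we have $B_0=2B_c$, so the setting of \cite{GMV} is the case
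$d=2$, $\Gamma=\{0\}$. Theorem~\ref{t:box} is new in the plane as well, since the
box need not be convex or simply connected.
\item[ii.] The starting measure enters only through the number $p_\nu$. There is
thus no other metastable state on the time scale $\tm$. Points i--iii do not
require monotone rates.
\item[iii.] In one respect \cite{GMV} remains more precise in its own setting. Its
killing rate is $e^{-\epsilon/h}$ and its averaging windows have length about
$e^{Av/2}$. Our $\theta$ and $\Theta$ are exponentially shorter than $\tm$, but
$\delta$ is not explicit, because we bound the depth of possible intermediate
traps instead of excluding them.
\item[iv.] The first case of Theorem~\ref{t:inf} is the lower bound left open in
\cite{BGW}. The second case is proved there, with a rate of convergence, under
their assumptions on $\beta$; we give a proof for all $\beta>\beta_c$. We do not
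extend the expansion in powers of $h$ of \cite{SS}, and the law of $X_\infty$ on
its critical time scale remains unknown.
\end{itemize}

Section~\ref{s:tools} gathers static and dynamical tools and reduces
Theorem~\ref{t:box} to four estimates. Section~\ref{s:lower} bounds exit times from
below, in $\Lambda_h$ and in arbitrarily large volumes. Section~\ref{s:upper}
bounds local relaxation times from above, and Section~\ref{s:proofs} concludes.
Asymptotic notation refers to $h\to0$ with all other parameters fixed, and
inequalities are meant for small enough $h$. Positive constants $c$ and $C$ never
depend on $h$.

\section{Tools, notation and strategy}\label{s:tools}

We need fields that vary in space. For $a:\Lambda\to\R$ put
$$
U_a=h^d\sum_{x\in\Lambda}a(x)u_x,\qquad |a|_1=h^d\sum_{x\in\Lambda}|a(x)|,\qquad
\mu^a_{\Lambda,\xi}\propto e^{vU_a}\mu_{\Lambda,\xi,0}.
$$
This is the Ising measure with magnetic field $ha(x)/m^*$ at $x$, and we simply
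call $a$ a {\it field}. We omit $\xi$ when it is minus, so that
$\mu=\mu^{m^*}_{\Lambda_h}$. The values $a(x)=\pm\infty$ are allowed, and mean that
the spin at $x$ is frozen to $\pm1$. A field is {\it bounded} if it is bounded
uniformly in $x$ and $h$.

Three elementary facts will be used throughout. By the FKG inequality,
$\mu^a_{\Lambda,\xi}$ increases with $a$ and $\xi$ for the stochastic order
$\preceq$, and $\mu^a_\Lambda$ increases with $\Lambda$. Reversing one spin of
$\xi$ changes each $\mu^a_{\Lambda,\xi}(\sigma)$ by a factor of at most
$e^{4d\beta}$. Finally, if $\sigma\le\sigma'$, then
\begin{equation}\label{e:hamming}
\#\{x\in\Delta:\sigma(x)\ne\sigma'(x)\}
=m^*h^{-d}\bigl(V_\Delta(\sigma')-V_\Delta(\sigma)\bigr).
\end{equation}

\subsection{The Wulff construction}\label{s:wulff}
Let $\tau$ be the surface tension, normalized so that a flat interface with normal
$\mathbf n$ and large area $S$ has weight $e^{-\beta\tau(\mathbf n)S+o(S)}$. Then
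$W$ is the dilate of unit volume of
$\bigcap_{\mathbf n}\{x:x\cdot\mathbf n\le\tau(\mathbf n)\}$, and $w_\beta$ is the
integral of $\tau$ over $\partial W$. The set $W$ is compact and convex, with $0$
in its interior. The only deep result we use is the following one, at zero field.

\begin{prp}[Wulff construction]\label{p:wulff}
Let $B>0$ and $Q=\Lambda([-L,L]^d)$, with $L$ large enough depending on $B$. Then
$$
\lim_{h\to0}\frac1v\ln\mu^0_Q(V_Q\ge B^d)=-w_\beta B^{d-1}.
$$
Moreover, for each $\delta>0$, with $\mu_Q^0(\cdot\,|\,V_Q\ge B^d)$-probability
tending to one, some translate $\Delta\subset Q$ of $\Lambda(BW)$ satisfies
$V_\Delta\ge B^d-\delta$.
\end{prp}

For $d=2$ see \cite{Io1,Io2,IS}. For $d\ge3$ this is due to Bodineau \cite{Bo1} and
to Cerf and Pisztora \cite{CP}; the two conditions on the temperature in \cite{CP}
hold for all $\beta>\beta_c$ by \cite{Bo2,Bo3}. A survey is \cite{BIV}.

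\subsection{Block updates and censoring}
For a measure $\rho$ on $\Omega_\Lambda$ let
$\cD_\rho(f)=\sum_{x\in\Lambda}\rho((\nabla_xf)^2)$. The {\it Poincar\'e constant}
of $\rho$ is the best constant in $\Var_\rho\le C\,\cD_\rho$. Up to a bounded
factor, it is the inverse spectral gap of any Glauber dynamics for $\rho$.

For $\Delta\subset\Lambda$, the {\it block update} $E^a_\Delta$ is the Markov kernel
that keeps $\sigma$ outside $\Delta$ and resamples it in $\Delta$ from
$\mu^a_{\Delta,\sigma}$. Suppose that $a$ is bounded and that each connected
component of $\Delta$ fits in a cube of side $\ell$. Then, with
$\rho=\mu^a_{\Lambda,\xi}$ and $C=C(d,\beta)$,
\begin{equation}\label{e:paths}
\rho\bigl((f-E^a_\Delta f)^2\bigr)\le e^{C\ell^{d-1}}\sum_{x\in\Delta}\rho\bigl((\nabla_xf)^2\bigr).
\end{equation}
For one component this is the canonical path bound for the lexicographic order
\cite{Sin,Mar,Sch}. The general case follows by tensorization, since the components
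are conditionally independent.

For Theorem~\ref{t:inf} only, we need the censoring inequality of Peres and Winkler
\cite{PW}. We recall a proof for general rates, in the spirit of \cite{FK}. Let
$P_t$ be the semigroup of the dynamics for $\rho=\mu^{m^*}_\Lambda$. Let
$P^\Delta_t$, with generator $\cL^\Delta$, be obtained by suppressing the flips
outside $\Delta$.

\begin{lmm}\label{l:censor}
Assume attractive rates and $t_1+\dots+t_k\le t$. If $\nu/\rho$ is a decreasing
function, then $\nu P^{\Delta_1}_{t_1}\cdots P^{\Delta_k}_{t_k}\preceq\nu P_t$. If
it is increasing, the order is reversed.
\end{lmm}

\noindent{\bf Proof:}
These semigroups are self-adjoint in $L^2(\rho)$ and preserve monotone functions.
For $g$ decreasing and $f$ increasing,
$\rho(g(\cL-\cL^\Delta)f)=-\frac12\sum_{x\notin\Delta}\rho(w\,\nabla_xg\,\nabla_xf)\ge0$.
Hence
$$
\rho\bigl(g(P_t-P_t^\Delta)f\bigr)
=\int_0^t\rho\bigl((P_sg)(\cL-\cL^\Delta)P^\Delta_{t-s}f\bigr)\,ds\ge0 .
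$$
Fill the remaining time with $\Delta=\emptyset$ and replace the factors one at a
time. \qed

\subsection{Free energy estimates}
A family of sets $\Lambda$, indexed by $h$, is {\it regular} if
$|\Lambda|=O(h^{-d})$ and only $o(h^{-d})$ of its sites have a neighbour outside
$\Lambda$. A {\it body} is a bounded subset $D$ of $\R^d$ whose boundary has
measure zero. In that case $\Lambda(D)$ is regular and $h^d|\Lambda(D)|$ tends to
the volume $|D|$.

The set $\Gamma+B_{\max}W$ is a body. Indeed, let $N$ be what remains of it after
removing the open set $\Gamma+B_{\max}\,{\rm int}\,W$. Each point of $N$ lies in a
translate of $B_{\max}W$ whose interior misses $N$. So $N$ has no Lebesgue density
point, and $|N|=0$.

We call an event {\it negligible} if its probability is at most $e^{-ch^{-d}}$. It
remains so when the measure is multiplied by a density of size $e^{O(v)}$. Given an
integer $r$, the {\it fine grid} is the set of sites of $\Lambda$ with some
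coordinate in $r\Z$. We write $\overline F$ for the conditional expectation of $F$
given the spins on the fine grid.

\begin{lmm}\label{l:grid}
Let $\Lambda$ be regular and $M,\delta>0$. For all large enough $r$ and then small
enough $h$, the following holds under $\mu^a_{\Lambda,\xi}$, uniformly in $\xi$, in
the fields $a$ and $\kappa$ bounded by $M$, and in $\Delta$ and $F$.
\begin{itemize}
\item[a)] $h^d\sum_{x\in\Lambda}{\rm dist}(\overline u_x,[0,1])\le\delta$.
\item[b)] $\overline{e^{vU_\kappa}}\le e^{(|\kappa_+|_1+\delta)v}$, and the event
$\{U_\kappa>|\kappa_+|_1+\delta\}$ is negligible. In particular, for each
$\Delta\subset\Lambda$, outside a negligible event,
\begin{equation}\label{e:range}
-\delta\le V_\Delta\le h^d|\Delta|+\delta .
\end{equation}
\item[c)] If $|\nabla_xF|\le h^d$ for all $x$, there is a constant $c_F$ between
$\min F$ and $\max F$ such that $\{|F-c_F|>V_\Lambda+\delta\}$ is negligible.
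\end{itemize}
\end{lmm}

\noindent{\bf Proof:}
Suppose that the cube of radius $\sqrt r$ around $x$ lies in $\Lambda$ and misses the
grid. By FKG, $\overline u_x$ lies between the means of $u_x$ in this cube with
minus boundary condition and field $-M$, and with plus boundary condition and field
$M$. These tend to $0$ and $1$ when $h\to0$ and then $r\to\infty$. There are
$O(r^{-1/2})|\Lambda|+o(h^{-d})$ other sites, and a) follows.

Given the grid spins, the cells are independent, and each has at most $r^d$ sites.
If $|\nabla_xF|=O(h^d)$, the bounded differences inequality therefore gives
$\overline{e^{s(F-\overline F)}}\le e^{C_rs^2h^d}$ for all real $s$. Hence
$\{|F-\overline F|>\delta\}$ is negligible and
$\overline{e^{v(F-\overline F)}}\le e^{o(v)}$. By a),
$\overline U_\kappa\le|\kappa_+|_1+M\delta$. This proves b), after reducing
$\delta$.

For c), let $c_F$ and $c_V$ be the values of $\overline F$ and $\overline V_\Lambda$
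when all grid spins are minus. A monotone coupling, \eqref{e:hamming} and a) give
$|\overline F-c_F|\le\overline V_\Lambda-c_V\le\overline V_\Lambda+\delta$. We
conclude with the concentration of $F$ and $V_\Lambda$, again reducing $\delta$.
\qed

\medskip
Next we move Proposition~\ref{p:wulff} from cubes to other domains. We do so by
cutting along a surface that carries few defects, as in the minimal section argument
of \cite{Bo1,BIV}. Variants of this idea will return in Sections \ref{s:large} and
\ref{s:chains}.

\begin{lmm}\label{l:zero}
Let $B,\delta>0$, let $D$ be a body and $\Lambda=\Lambda(D)$. Uniformly in
$\Delta\subset\Lambda$,
\begin{equation}\label{e:up}
\mu^0_\Lambda(V_\Delta\ge B^d)\le e^{-(w_\beta B^{d-1}-o(1))v}.
\end{equation}
If $\Delta=\Lambda(z+BW)$ with $z+BW\subset D$, then
\begin{equation}\label{e:low}
\mu^0_\Lambda(V_\Delta\ge B^d-\delta)\ge e^{-(w_\beta B^{d-1}+o(1))v}.
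\end{equation}
\end{lmm}

\noindent{\bf Proof:}
For a large cube $Q\supset\Lambda$ and $\epsilon>0$, the left-hand side of
\eqref{e:up} is at most
$\mu^0_Q(V_Q\ge B^d-\epsilon)+\mu^0_Q(V_{Q\setminus\Delta}<-\epsilon)$. We apply
Proposition~\ref{p:wulff} and \eqref{e:range}, and let $\epsilon\to0$.

For \eqref{e:low}, by monotonicity in the domain and a slight reduction of $B$, we
may assume $\Lambda=\Delta=\Lambda(BW)$. Take $b<B$ close to $B$ and $\epsilon$
small, and set $\Delta'=\Lambda(bW)$. The increasing event
$\cE=\{V_{\Delta'}\ge b^d-\epsilon\}$ then implies $V_\Delta\ge B^d-\delta$. By
Proposition~\ref{p:wulff} and a union bound, one of the $O(h^{-d})$ translates of
$\cE$ has probability at least $e^{-(w_\beta b^{d-1}+o(1))v}$ in a large cube. In
the cube $Q$ with twice the side, $\mu^0_Q(\cE)$ obeys the same bound.

Let $\rho=\mu^0_Q(\cdot\,|\,\cE)$, so that $\rho\succeq\mu^0_Q\succeq\mu^0_\Delta$.
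By \eqref{e:up}, $\rho(V_Q)\le b^d+o(1)$. Then \eqref{e:range} gives
$\rho(V_{\Delta\setminus\Delta'})\le\epsilon+o(1)$ and
$\mu^0_\Delta(V_{\Delta\setminus\Delta'})\ge-o(1)$. A monotone coupling of $\rho$ and
$\mu^0_\Delta$ thus has on average at most $2\epsilon h^{-d}$ disagreements in
$\Delta\setminus\Delta'$. This set contains the disjoint layers of sites at graph
distance $j$ from $\Delta'$, for $1\le j\le c(B-b)/h$. One of them, $S$, carries on
average at most $C\epsilon v/(B-b)$ disagreements.

Let $G$ be the $\mu^0_Q$-probability, given the spins on $S$, that all spins of
$Q\setminus\Delta$ are minus. The Markov property gives
$$
\mu^0_\Delta(\cE)=\frac{\mu^0_Q(\one_\cE G)}{\mu^0_Q(G)}
=\mu^0_Q(\cE)\,\rho(G)\,\mu^0_\Delta(1/G)
\ge\mu^0_Q(\cE)\,e^{\rho(\ln G)-\mu^0_\Delta(\ln G)},
$$
where the last step is Jensen's inequality. Since $|\nabla_x\ln G|\le4d\beta$, the
exponent is at least $-C\epsilon v/(B-b)$. Now let $\epsilon\to0$. \qed

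\medskip
Let $D_B$ be a translate of $BW$ and $y$ an interior point of it. The sets
$D_b=y+(b/B)(D_B-y)$, $0\le b\le B$, are nested translates of $bW$. To a
nonincreasing $\alpha:[0,B]\to[0,\infty)$ we associate a {\it radial field} on
$\Lambda(D_B)$ and its free energy:
$$
a(x)=\alpha\bigl(\min\{b:hx\in D_b\}\bigr),\qquad
\phi_\alpha(b)=w_\beta b^{d-1}-I_\alpha(b),\qquad
I_\alpha(b)=\int_0^b\alpha(s)\,{\rm d}(s^d).
$$

\begin{lmm}\label{l:radial}
Let $\Lambda=\Lambda(D_B)$. Under $\mu^a_\Lambda$, the variable $V_\Lambda$ satisfies
a large deviation principle with speed $v$. Its rate is
$\phi_\alpha(b)-\min_{[0,B]}\phi_\alpha$ at the point $b^d\in[0,B^d]$, and is
infinite outside this interval.
\end{lmm}

\noindent{\bf Proof:}
By \eqref{e:range} and compactness, it is enough to show that, for $b\in[0,B]$,
$$
\frac1v\ln\mu^0_\Lambda\bigl(e^{vU_a}\one\{|V_\Lambda-b^d|\le2\delta\}\bigr)
$$
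tends to $-\phi_\alpha(b)$ when $h\to0$ and then $\delta\to0$. Apply
Lemma~\ref{l:grid}~b) to $\kappa=a-\alpha(b)$ and to
$\kappa=\alpha(0)\one_{\Lambda(D_b)}-a$. Outside a negligible event we get
$$
I_\alpha(b)+\alpha(0)\bigl(V_{\Lambda(D_b)}-b^d\bigr)-\delta\le U_a
\le I_\alpha(b)+\alpha(b)\bigl(V_\Lambda-b^d\bigr)+\delta .
$$
The upper bound now follows from \eqref{e:up}. For the lower bound, restrict to
$\{V_{\Lambda(D_b)}\ge b^d-\delta\}$ and use \eqref{e:low}; this event is certain if
$b=0$. By \eqref{e:range} and \eqref{e:up}, only a vanishing fraction of it violates
$|V_\Lambda-b^d|\le2\delta$. \qed

\subsection{Exit rate and low eigenvalues}
We return to the dynamics $X$ in $\Lambda_h$, with semigroup $P_t$. Let
$0<\gamma\le\gamma_2$ be the first two nonzero eigenvalues of $-\cL$, counted with
multiplicity. The {\it exit rate} from $\cR$ is
$$
\Phi=\sum_{\sigma\in\cR}\ \sum_{x:\,\sigma^x\in\cS}\mu_\cR(\sigma)w(\sigma,\sigma^x).
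$$
\noindent{\bf Hypothesis $(\mathcal H)$:} {\it There is $c\in(0,A)$ such that}
$$
\mu(\cR)\le e^{-cv},\qquad \Phi\le e^{-(A-o(1))v},\qquad
\gamma\ge e^{-(A+o(1))v},\qquad \gamma_2\ge e^{-(A-c)v}.
$$
That an isolated small eigenvalue produces a two state behaviour is a classical idea;
see \cite{Dav,BEGK}. We need the following form of it.

\begin{lmm}\label{l:reduce}
Hypothesis $(\mathcal H)$ implies Theorem~\ref{t:box} for every $\delta<c/20$.
\end{lmm}

\noindent{\bf Proof:}
The test function $\one_\cR$ gives $\gamma\le\Phi/\mu(\cS)$, so both $\gamma$ and
$\Phi$ equal $e^{-(A+o(1))v}$. Put $\theta_0=e^{(A-20\delta)v}$,
$\eta=e^{-19\delta v}$ and $q=e^{-\gamma\theta}$. Then $\mu(\cR)$, $\gamma\theta_0$
and $\Phi\theta_0$ are $O(\eta)$, while $1-q=e^{-(16\delta+o(1))v}$. All error terms
below are uniform in $\nu$ and $t$, and for measures they refer to $\|\cdot\|$.

{\it One-time laws.} Let $\psi$ be a normalized eigenfunction for $\gamma$. Since
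$\min_\sigma\mu(\sigma)\ge e^{-O(h^{-d})}$, the spectral decomposition gives, for
$t\ge\theta_0$,
\begin{equation}\label{e:spec}
\|\nu P_t-\mu-e^{-\gamma t}\nu(\psi)\,\psi\mu\|
\le e^{-\gamma_2t}\max_\sigma\mu(\sigma)^{-1/2}\le\eta .
\end{equation}
By reversibility $\|\mu_\cR\cL\|=\Phi$, so that
$\|\mu_\cR P_t-\mu_\cR\|\le t\Phi$. With $\nu=\mu_\cR$ and $t=\theta_0$ in
\eqref{e:spec} we get $\mu_\cR(\psi)\,\psi\mu=\mu_\cR-\mu+O(\eta)$. In particular we
may define $p=\psi/\mu_\cR(\psi)$. Evaluating \eqref{e:spec} on $\cR$ at time
$\theta_0$ shows that $p$ takes its values in $[-O(\eta),1+O(\eta)]$. Therefore
\begin{equation}\label{e:two}
\nu P_t=\mu+e^{-\gamma t}\nu(p)(\mu_\cR-\mu)+O(\eta),\qquad t\ge\theta_0,
\end{equation}
and $p_\nu=q\nu(p)+O(\eta)$. Since $\mu_\cR(p)=1$, the largest distance to
equilibrium at time $t\ge\theta_0$ is $e^{-\gamma t}+O(\eta)$. Hence
$\gamma\tm=1+O(\eta)$. This proves the asymptotics of $\tm$ and the second half of~i.
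We also have $1-p_{\mu_\cR}\le\theta\Phi$, which gives the bounds in iv; for
attractive rates we use that $\cR$ is decreasing.

{\it The transition time.} Let $\mathsf L_\nu$ be the law of $(T,X(T))$ and
$\mathsf L'_\nu$ that of $(\theta+T,X(T))$. Let $\mathsf M$ be the law of
$(\theta,\sigma)$, with $\sigma$ drawn from $\mu$. The Markov property at time
$\theta$ and \eqref{e:two} give
$$
\mathsf L_\nu=(1-p_\nu)\mathsf M+p_\nu\mathsf L'_{\mu_\cR}+O(\eta),\qquad
\mathsf L_{\mu_\cR}=(1-q)\mathsf M+q\mathsf L'_{\mu_\cR}+O(\eta).
$$
Without its error term, the second equation is solved by the law of
$(\theta N,\sigma)$, where $\Pb(N>k)=q^k$ and $\sigma$ is an independent sample of
$\mu$. Subtracting, we find that $\mathsf L_{\mu_\cR}$ is within
$O(\eta)/(1-q)\le e^{-2\delta v}$ of this law. This proves ii and the first half
of~i.

{\it Time averages.} Let $e(\nu)$ be the mean time spent in $\cS$ before $T$, and
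$e^*=\max_\nu e(\nu)<\infty$. The same decomposition gives
$$
e^*\le\theta+e(\mu_\cR)+O(\eta)e^*,\qquad
e(\mu_\cR)\le\theta^2\Phi+q\,e(\mu_\cR)+O(\eta)e^*,
$$
so that $e^*\le\theta e^{o(v)}$. Set $\theta_1=e^{(A-3\delta)v}$. Except with
probability $O(e^{-2\delta v})$, we have $T\le e^{(A+\delta)v}$ and the time spent in
$\cS$ before $T$ is at most $\theta_1$.

Let $\|f\|_\infty=1$ and $\tilde f=f-\mu_\cR(f)\one_\cR-\mu(f)\one_\cS$. By
\eqref{e:two}, $\|P_t\tilde f\|_\infty=O(\eta)$ for $t\ge\theta_0$. The average of
$\tilde f(X(\cdot))$ over any interval $[k\theta_1,(k+1)\theta_1]$ thus has second
moment $O(\theta_0/\theta_1+\eta)=O(e^{-17\delta v})$. There are $O(e^{4\delta v})$
such intervals before time $e^{(A+\delta)v}$. By Chebyshev's inequality all these
averages are at most $e^{-2\delta v}$ in absolute value, except with probability
$O(e^{-9\delta v})$. A window of length $\Theta$ inside $[0,T]$ is a union of such
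intervals, up to a length $2\theta_1$. Since
$|f-\mu_\cR(f)-\tilde f|\le2\cdot\one_\cS$ and $\theta_1/\Theta=e^{-2\delta v}$, point
iii follows. \qed

\medskip
The first two estimates of $(\mathcal H)$ are static. For the other two, we add to
$m^*$ a field $\kappa$ that destroys the barrier, and show that the modified measure
has a small Poincar\'e constant. Removing $\kappa$ costs at most $e^{|\kappa|_1v}$,
and $|\kappa|_1$ can be taken close to $A$. The cost is exponentially smaller on
configurations that already contain some plus phase where $\kappa$ acts. This gain
separates $\gamma_2$ from $\gamma$.

\section{Lower bounds for exit times}\label{s:lower}

\subsection{In the box}
\begin{lmm}\label{l:exit}
There is $c>0$ such that $\mu(\cR)\le e^{-cv}$. Moreover $\Phi\le e^{-(A-o(1))v}$.
\end{lmm}

\noindent{\bf Proof:}
Write $V=V_{\Lambda_h}$ and $\mu=Z^{-1}e^{m^*vV}\mu^0_{\Lambda_h}$. By \eqref{e:range}
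and \eqref{e:up}, $V\to0$ in $\mu^0_{\Lambda_h}$-probability, so
$Z\mu(\cR)\ge e^{-o(v)}$. Since $\phi\ge0$ on $[0,B_c]$, cutting $[0,B_c^d]$ into
short intervals and using \eqref{e:up} gives $Z\mu(\cR)\le e^{o(v)}$. By
\eqref{e:low} and \eqref{e:range}, $Z\ge e^{(-\phi(B_{\max})-o(1))v}$. As
$\phi(B_{\max})<0$, the first claim follows. A configuration of $\cR$ with a neighbour
in $\cS$ has $|V-B_c^d|\le h^d/m^*$. By \eqref{e:up}, this event has $\mu$-probability
at most $Z^{-1}e^{-(A-o(1))v}$, and the total jump rate is $O(h^{-d})$. \qed

\subsection{In arbitrarily large volumes}\label{s:large}
In a volume much larger than $h^{-d}$, the field is no longer a surface order
perturbation. We stabilize the minus phase by penalizing supercritical droplets, and
show that the penalized measure can be analysed locally.

Fix $L\ge1$ and let $\ell=\lceil L/h\rceil$. Let $\T$ be a discrete torus with any
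side larger than $10\ell$, and $\mu_\T$ the Ising measure on $\T$ with field $h$. Let
$\cQ$ be the set of all cubes of side $2\ell$ in $\T$. Define
$$
\chi(V)=2m^*(V-B_c^d)_+,\qquad \Pi=\ell^{-d}\sum_{Q\in\cQ}\chi(V_Q),\qquad
\pi\propto e^{-v\Pi}\mu_\T .
$$
With $J(V)=w_\beta V_+^{1-1/d}$ and $\varsigma=A/B_c^d=m^*/(d-1)$, we have
\begin{equation}\label{e:linear}
J(V)-m^*V+\chi(V)\ge\varsigma V,\qquad V\in\R .
\end{equation}
This is clear for $V\le0$ and follows from concavity on $[0,B_c^d]$. Beyond $B_c^d$,
the left-hand side has slope at least $m^*\ge\varsigma$.

\begin{lmm}\label{l:penal}
There is $C_0=C_0(d)$ such that, uniformly in $\T$ and in the events $\cE$ with
$\pi(\cE)\ge e^{-Av}$,
$$
\Bigl(\varsigma-\frac{C_0}L\Bigr)\max_{Q\in\cQ}\pi(V_Q\,|\,\cE)\le-\frac1v\ln\pi(\cE)+o(1).
$$
\end{lmm}

\noindent{\bf Proof:}
Let $\pi'=\pi(\cdot\,|\,\cE)$, and let $V^*$ be the maximum in the statement. Choose
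coordinates so that it is attained at $Q^*=[\ell,3\ell)^d$. The cube
$\Delta=[-2\ell,6\ell)^d$ is a disjoint union of $4^d$ cubes of $\cQ$, so
$\pi'(V_\Delta)\le4^dV^*$. The boundary condition, the field and the penalty each
change the weights in $\Delta$ by a factor $e^{O(v)}$. The marginal of $\pi'$ on
$\Delta$ is therefore at most $e^{O(v)}\mu^0_\Delta$, and events that are negligible
for $\mu^0_\Delta$ are negligible for $\pi'$.

Fix $\delta>0$. For $s\in\{0,\dots,\ell-1\}^d$, cut the cube $s+[0,3\ell)^d$, which
contains $Q^*$, into $3^d$ tiles of side $\ell$. Let $S_s$ be the union of the inner
boundaries of the tiles. Let $I_1,\dots,I_{3^d}$ be what remains of the tiles, and $I$
their union. Every $Q\in\cQ$ that meets $I$ is contained in $\Delta$, and there are at
most $(5\ell)^d$ of them. Set
$$
\Pi_s=\ell^{-d}\sum_{Q\in\cQ}\chi(V_{Q\setminus I}),\qquad
Y_s=\sum_iJ(V_{I_i})-m^*V_I+\Pi-\Pi_s .
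$$
We bound the mean of $Y_s$ from both sides.

{\it Lower bound.} By \eqref{e:range}, outside a negligible event, $V_{I\setminus Q^*}$
and all the variables $V_{Q\setminus I}$ and $V_{Q\cap I_i}$, for $Q$ meeting $I$, are
at least $-\delta$. The function $\chi$ is Lipschitz, nonnegative and superadditive on
$[0,\infty)$, so that
$$
\chi(V_Q)-\chi(V_{Q\setminus I})\ge\sum_{i:\,I_i\subset Q}\chi(V_{I_i})-C\delta .
$$
Each $I_i$ lies in at least $\ell^d$ cubes of $\cQ$. Hence
$\Pi-\Pi_s\ge\sum_i\chi(V_{I_i})-C\delta$, and \eqref{e:linear} gives
$Y_s\ge\varsigma V_I-C\delta$. Since $|S_s|=O(v)$, we also have
$V_I\ge V_{Q^*}-\delta-o(1)$. As $Y_s$ is bounded,
\begin{equation}\label{e:Ylow}
\pi'(Y_s)\ge\varsigma V^*-C\delta-o(1).
\end{equation}

{\it Upper bound.} Let $\mathcal N_s$ be the event that $|V_I|\le\delta$ and
$|V_{Q\cap I}|\le\delta$ for all $Q\in\cQ$. Define two functions of the spins on $S_s$:
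$$
Z_s(\sigma)=\mu^0_{I,\sigma}\bigl(e^{v\sum_iJ(V_{I_i})}\bigr)\ge1,\qquad
Z'_s(\sigma)=\mu^0_{I,\sigma}(\mathcal N_s)\le1 .
$$
Given the spins outside $I$, the law $\pi$ is obtained by normalizing
$e^{v(m^*V_I-\Pi+\Pi_s)}\mu^0_{I,\sigma}$. Restricting to $\mathcal N_s$ shows that the
normalizing constant is at least $e^{-C\delta v}Z'_s$. Consequently
$\pi(e^{vY_s}Z'_s/Z_s)\le e^{C\delta v}$. We use $\pi'\le\pi/\pi(\cE)$ and Jensen's
inequality, and then average over $s$:
\begin{equation}\label{e:Yup}
\ell^{-d}\sum_s\pi'(Y_s)\le-\frac1v\ln\pi(\cE)+C\delta+\pi'(F),\qquad
F=\frac1{v\ell^d}\sum_s\ln\frac{Z_s}{Z'_s}.
\end{equation}

{\it The boundary term.} We first show that $\mu^0_\Delta(F)=o(1)$. The function $Z_s$
is a product over the sets $I_i$. By Jensen's inequality, the DLR equations and
\eqref{e:up},
$$
\mu^0_\Delta(\ln Z_s)\le\sum_i\ln\mu^0_\Delta\bigl(e^{vJ(V_{I_i})}\bigr)=o(v).
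$$
By \eqref{e:range} and \eqref{e:up}, $\mu^0_\Delta(Z'_s)=\mu^0_\Delta(\mathcal N_s)\to1$.
So $Z'_s\ge1/2$ with probability tending to one. The oscillation of $\ln Z'_s$ is
$O(|S_s|)=O(v)$, and therefore $\mu^0_\Delta(\ln Z'_s)=o(v)$. Both bounds are uniform
in $s$.

A given site belongs to $S_s$ for at most a fraction $2d/\ell$ of the shifts $s$. Hence
$$
|\nabla_xF|\le\frac{8d\beta}v\cdot\frac{2d}\ell\le\frac{16d^2}L\,h^d .
$$
Apply Lemma~\ref{l:grid}~c) to $LF/(16d^2)$, and integrate the resulting inequality
under both $\pi'$ and $\mu^0_\Delta$. Since $\mu^0_\Delta(V_\Delta)\to0$, we obtain
$$
\pi'(F)\le\mu^0_\Delta(F)+\frac{16d^2}L\bigl(\pi'(V_\Delta)+2\delta\bigr)+o(1)
\le\frac{16d^24^d}L\,V^*+C\delta+o(1).
$$
Combine this with \eqref{e:Ylow} and \eqref{e:Yup}, and let $\delta\to0$. \qed

\begin{cor}\label{c:torus}
Given $\epsilon>0$, for $L$ large enough, $\pi(\sigma(0))\le-m^*+o(1)$, and the Glauber
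semigroup $P_t^\T$ of $\mu_\T$ satisfies
$$
\|\pi P^\T_t-\pi\|\le t\,|\T|\,e^{-(A-\epsilon)v},\qquad t\ge0 .
$$
\end{cor}

\noindent{\bf Proof:}
The first claim is Lemma~\ref{l:penal} for the certain event, together with translation
invariance. Next let $\cE_Q=\{V_Q\ge B_c^d-h^d/m^*\}$. Either $\pi(\cE_Q)<e^{-Av}$ or
the lemma applies to $\cE_Q$. In both cases $\pi(\cE_Q)\le e^{-(A-\epsilon/2)v}$ for
large $L$. Now
$$
\pi\cL(\sigma)=\sum_x\bigl[\pi(\sigma^x)w(\sigma^x,\sigma)-\pi(\sigma)w(\sigma,\sigma^x)\bigr].
$$
By detailed balance, the term indexed by $x$ vanishes unless
$\Pi(\sigma^x)\ne\Pi(\sigma)$. This requires $\sigma,\sigma^x\in\cE_Q$ for some
$Q\ni x$. Thus $\|\pi\cL\|\le2w_{\max}|\T|(2\ell)^d\max_Q\pi(\cE_Q)$, and
$\|\pi P^\T_t-\pi\|\le t\|\pi\cL\|$. \qed

\section{Upper bounds for local relaxation times}\label{s:upper}

\subsection{Sweeps and chains of fields}\label{s:chains}
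In this subsection $D$ is a body, $\Lambda=\Lambda(D)$, $V=V_\Lambda$, and $\xi$ is a
fixed boundary condition. Fix $\delta\in(0,1]$ and let
$\ell=\lceil\sqrt\delta/h\rceil$. For $0\le k<\ell$, let $G_k$ be the set of sites of
$\Lambda$ with some coordinate equal to $k$ modulo $\ell$.

For a field $a$, possibly with infinite values, the {\it sweep} $K_a$ is the following
Markov kernel. Choose $k$ uniformly. Then apply the block updates $E^a_\Delta$ with
$\Delta$ equal, in turn, to $\Lambda\setminus G_k$, to the even sites of $G_k$, and to
the odd sites of $G_k$. The kernel $K_a$ preserves $\mu^a_{\Lambda,\xi}$, and
$K_a(\sigma,\cdot)$ increases stochastically with $\sigma$ and $a$. For bounded $a$, the
three blocks satisfy \eqref{e:paths} with constant $e^{C\sqrt\delta v}$.

\begin{lmm}\label{l:couple}
There is $C_1=C_1(d,\beta)$ such that the following holds with
$n=\lceil e^{C_1\sqrt\delta v}\rceil$. Let $\rho\preceq\rho'$ be probability measures,
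$s\in\R$ and $\epsilon\ge0$. Suppose that
$$
\rho K_a^t(V<s)+\rho'K_a^t(V>s+3\delta)\le\epsilon,\qquad1\le t\le n .
$$
Then $\|\rho K_a^n-\rho'K_a^n\|\le\epsilon+e^{-v}$.
\end{lmm}

\noindent{\bf Proof:}
Let $\sigma\le\sigma'$. Removing from $K_a(\sigma,\cdot)$ and $K_a(\sigma',\cdot)$ their
common part leaves two stochastically ordered measures. By Strassen's theorem, the two
laws have a coupling that is both ordered and maximal.

Suppose in addition that $V(\sigma')-V(\sigma)\le3\delta$. By \eqref{e:hamming}, the two
configurations differ at no more than $3\delta h^{-d}$ sites. Each site lies in at most
$d$ of the sets $G_k$, so some $G_k$ contains at most $3d\sqrt\delta h^{1-d}$ of these
sites. Given $k$, the probability of any outcome of the sweep depends on the initial
configuration only through its spins on $G_k$. It changes by a factor of at most
$e^{8d\beta}$ when one of them is reversed. The common part therefore has mass at least
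$$
p=\ell^{-1}e^{-24d^2\sqrt\delta\,v}.
$$
Start two chains from an ordered coupling of $\rho$ and $\rho'$, and use the above
coupling at each step. The probability $q_t$ that they differ at time $t$ satisfies
$q_{t+1}\le q_t-p(q_t-\epsilon)$ for $1\le t<n$. Hence $q_n\le\epsilon+(1-p)^{n-1}$, and
any $C_1>24d^2$ will do. \qed

\medskip
We now move from the extreme configurations to equilibrium through a sequence of nearby
Gibbs measures. Releasing a monotone system gradually is a familiar device
\cite{SS,MT,BGW,GG}. Thanks to Lemma~\ref{l:couple}, each stage here requires only a law
of large numbers for the magnetization.

\begin{dfn}
A {\em $\delta$-chain} is a sequence of fields
$-\infty=a_0\le a_1\le\dots\le a_k=+\infty$, with $k$ independent of $h$, such that $V$
converges in $\mu^{a_j}_{\Lambda,\xi}$-probability to a constant $V_j$ for each $j$, and
$V_j-V_{j-1}\le\delta$ for $j\ge1$.
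\end{dfn}

\begin{prp}\label{p:chain}
If a bounded field $a$ belongs to a $\delta$-chain, then the Poincar\'e constant of
$\mu^a_{\Lambda,\xi}$ is at most $e^{C\sqrt\delta v}$, with $C=C(d,\beta)$.
\end{prp}

\noindent{\bf Proof:}
Write $\rho_j=\mu^{a_j}_{\Lambda,\xi}$ and $K_j=K_{a_j}$, and let $a=a_i$. By
monotonicity, $\rho_{j-1}K_j^t\succeq\rho_{j-1}$ and $\rho_jK_{j-1}^t\preceq\rho_j$ for
all $t$. Apply Lemma~\ref{l:couple} to $\rho_{j-1}\preceq\rho_j$, with
$s=V_{j-1}-\delta$ and with each of the two kernels:
$$
\|\rho_{j-1}K_j^n-\rho_j\|\to0,\qquad\|\rho_jK_{j-1}^n-\rho_{j-1}\|\to0 .
$$
Now $K_a^{ni}(-,\cdot)\succeq\rho_0K_1^n\cdots K_i^n$, and the latter measure is within
$o(1)$ of $\rho_i$. The symmetric statement holds from the all plus configuration.
Uniformly over increasing $f$ with values in $[0,1]$, we get
$$
\rho_i(f)-o(1)\le K_a^{nk}f(-)\le K_a^{nk}f(+)\le\rho_i(f)+o(1).
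$$
So $K_a^{nk}$ at least halves the oscillation of every increasing function.

Any $f$ becomes increasing when we add to it ${\rm osc}(f)$ times the number of plus
spins. It is thus a difference of two increasing functions with oscillations at most
$(|\Lambda|+1)\,{\rm osc}(f)$. Also ${\rm osc}(f)\le e^{C|\Lambda|}\|f-\rho_i(f)\|_2$,
with the norm of $L^2(\rho_i)$. Hence
$\|K_a^Nf-\rho_i(f)\|_2\le\frac12\|f-\rho_i(f)\|_2$ for some $N=O(n|\Lambda|)$. Block
updates are contractions of $L^2(\rho_i)$, so telescoping and \eqref{e:paths} give
$$
\tfrac12\|f-\rho_i(f)\|_2\le\|f-K_a^Nf\|_2
\le3N\bigl(e^{C\sqrt\delta v}\,\cD_{\rho_i}(f)\bigr)^{1/2}.
$$
\qed

\medskip
Say that a body $D'$ is {\it full} for a bounded field $a$ if $V_{\Lambda(D')}\to|D'|$
in $\mu^a_{\Lambda(D')}$-probability. By \eqref{e:range}, this is equivalent to
$\mu^a_{\Lambda(D')}(V_\Delta)\ge h^d|\Delta|-o(1)$ for all
$\Delta\subset\Lambda(D')$. By FKG, fullness is then preserved by raising the field and
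by finite unions. Likewise, a body is full if it contains full bodies of volume
arbitrarily close to its own.

\begin{cor}\label{c:full}
Let $a$ be bounded, and suppose that $V\to|D|$ in $\mu^a_{\Lambda,\xi}$-probability.
Suppose that there are bodies $\emptyset=D^0\subset D^1\subset\dots\subset D^k=D$ with
$|D^j\setminus D^{j-1}|\le m^*\delta$, such that $D^j$ is full for $a$ when $j<k$. Then
$\mu^a_{\Lambda,\xi}$ has Poincar\'e constant at most $e^{C\sqrt\delta v}$, with
$C=C(d,\beta)$.
\end{cor}

\noindent{\bf Proof:}
Take first the fields equal to $a$ on $\Lambda(D^j)$ and to $-\infty$ elsewhere. Take
next the fields equal to $+\infty$ on $\{x:hx_1\le s\}$ and to $a$ elsewhere, for a fine
enough finite sequence of values of $s$. For each of these fields the set $\Lambda'$ of
unfrozen sites is regular. By FKG and \eqref{e:range},
$V_{\Lambda'}-h^d|\Lambda'|\to0$ in probability. The two values of $u_x$ differ by
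$1/m^*$, so this is a $\delta$-chain through $a$. \qed

\subsection{Removing an auxiliary field}
In this subsection and the next two, $D=\Gamma+B_{\max}W$, $V=V_{\Lambda_h}$ and
$\cD=\cD_\mu$. Bars denote conditional expectations under $\mu$ given the fine grid of
mesh $r$, and $g$ is any function of the spins on that grid. The next lemma is a
weighted form of the Holley--Stroock perturbation argument \cite{HS}. Working with such
functions $g$ replaces the maximum of $U_\kappa$, which is too large, by
$|\kappa_+|_1$.

\begin{lmm}\label{l:hs}
Let $\kappa$ be a bounded field such that $\tilde\mu=\mu^{m^*+\kappa}_{\Lambda_h}$ has
Poincar\'e constant at most $e^{\epsilon v}$. For all large enough $r$,
$$
\mu\Bigl(e^{v\overline U_\kappa}\bigl(g-\tilde\mu(g)\bigr)^2\Bigr)
\le e^{(|\kappa_+|_1+2\epsilon)v}\,\cD(g).
$$
\end{lmm}

\noindent{\bf Proof:}
By Jensen's inequality, the left-hand side is at most
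$\mu(e^{vU_\kappa}(g-\tilde\mu(g))^2)$. Since $\tilde\mu\propto e^{vU_\kappa}\mu$, this
is at most $e^{\epsilon v}\sum_x\mu(e^{vU_\kappa}(\nabla_xg)^2)$. Each $\nabla_xg$
depends only on the grid spins, so Lemma~\ref{l:grid}~b) applies. \qed

\subsection{On the metastable side}
\begin{lmm}\label{l:meta}
There are $V_0>0$ and a probability measure $\tilde\mu_0$ such that, for all large
enough $r$,
$$
\mu\bigl(\one\{\overline V\le V_0\}(g-\tilde\mu_0(g))^2\bigr)\le e^{Av/2}\,\cD(g).
$$
\end{lmm}

\noindent{\bf Proof:}
Fix $\delta$ so that the exponent $C\sqrt\delta$ in Corollary~\ref{c:full} is at most
$A/8$. Take $b$ with $b^d\le m^*\delta$, small enough for finitely many translates of
$bW$ contained in $D$ to cover all of $D$ but a volume $m^*\delta$. Take
$M>w_\beta/b$. On $[0,b]$ the function $w_\beta s^{d-1}-Ms^d$ has its only minimum at
$b$. By Lemma~\ref{l:radial}, these translates are full for the constant field $M$, and
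so are their successive unions.

Reversing all spins turns $u_x$ into $1-u_x$. Since $V\to0$ under $\mu^0_{\Lambda_h}$,
we have $V\to|D|$ under $\mu^0_{\Lambda_h,+}$, hence also under $\mu^M_{\Lambda_h,+}$.
Corollary~\ref{c:full} applies to this last measure. Reversing the spins again,
$\tilde\mu_0=\mu^{-M}_{\Lambda_h}$ has Poincar\'e constant at most $e^{Av/8}$. We use
Lemma~\ref{l:hs} with $\kappa=-(M+m^*)$ and take $V_0=A/(4M+4m^*)$. Then $\kappa_+=0$,
and $\overline U_\kappa\ge-A/4$ on $\{\overline V\le V_0\}$. \qed

\subsection{On the stable side}
Take $z\in\Gamma$ and a point $y$ in the interior of $D_{B_{\max}}=z+B_{\max}W$. Let
$D_b$ be the associated nested Wulff shapes, as in Lemma~\ref{l:radial}. We call the
interior of $D_{B_c/2}$ a {\it core}. It contains $y$, so the cores cover $D$ up to a
null set.

\begin{lmm}\label{l:catalyst}
For each core $O$ and each $\epsilon>0$, there is a bounded field $\kappa\ge0$ such that
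$\kappa\ge m^*$ on $\Lambda(O)$, $|\kappa|_1\le A+\epsilon$, and
$\mu^{m^*+\kappa}_{\Lambda_h}$ has Poincar\'e constant at most $e^{\epsilon v}$.
Moreover $D$ is full for the field $m^*$.
\end{lmm}

\noindent{\bf Proof:}
Since $B_{\max}>B_0$, each translate of $B_{\max}W$ is full for $m^*$, by
Lemma~\ref{l:radial}. Finite unions of the translates centred on $\Gamma$ exhaust the
volume of $D$, so $D$ is full.

For a small $\zeta>0$, let $a$ be equal to $m^*$ outside $\Lambda(D_{B_{\max}})$, and
inside it to the radial field associated with
$$
\alpha(b)=m^*\max\Bigl\{1,\frac{B_c}{b\vee\zeta^2}\Bigr\}+\zeta .
$$
Put $\kappa=a-m^*$. Then $\kappa\ge0$, and $\kappa\ge m^*$ on $\Lambda(O)$. The profile
$\alpha$ is chosen in view of the identity
$$
\phi'(b)=m^*\Bigl(\frac{B_c}b-1\Bigr)\,d\,b^{d-1}.
$$
First, this identity gives $|\kappa|_1\le\phi(B_c)+\zeta B_{\max}^d+o(1)$. Second, it
shows that $\phi_\alpha(b)+\zeta b^d$ is nonincreasing for $b\ge\zeta^2$. On this range
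$\phi_\alpha$ is thus strictly decreasing, and
$\phi_\alpha(b)\le w_\beta\zeta^2-\zeta b^d$. On $[0,\zeta^2]$, $\phi_\alpha$ is a
concave function of $b^d$, so it is at least $\min\{0,\phi_\alpha(\zeta^2)\}$.
Therefore, if $\zeta$ is small and $b^d\ge2w_\beta\zeta$, the only minimum of
$\phi_\alpha$ on $[0,b]$ is at $b$. By Lemma~\ref{l:radial}, $D_b$ is then full for $a$.

We can now reach $D$ through full bodies, with volume increments of at most
$2w_\beta\zeta$. We start with the sets $D_b$, from $b^d=2w_\beta\zeta$ to
$b=B_{\max}$. We then add translates $z'+B_{\max}W$, $z'\in\Gamma$, one at a time,
until the volume left is at most $2w_\beta\zeta$. Each addition can be made small:
since $\Gamma$ is connected, any finite subset of it can be visited from $z$ in finitely
many arbitrarily short steps within $\Gamma$. Corollary~\ref{c:full} gives a Poincar\'e
constant of at most $e^{C\sqrt\zeta v}$, and we take $\zeta$ small. \qed

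\begin{lmm}\label{l:stable}
For each $\epsilon>0$ and all large enough $r$,
$\Var_\mu(g)\le e^{(A+4\epsilon)v}\,\cD(g)$. For each $V_0>0$ there are $c>0$ and a
probability measure $\tilde\mu_1$ such that, for all large enough $r$,
$$
\mu\bigl(\one\{\overline V>V_0\}(g-\tilde\mu_1(g))^2\bigr)\le e^{(A-c)v}\,\cD(g).
$$
\end{lmm}

\noindent{\bf Proof:}
For $\kappa$ as in Lemma~\ref{l:catalyst} and $r$ large, Lemma~\ref{l:grid}~a) gives
$\overline U_\kappa\ge-\epsilon$ everywhere. The first claim follows from
Lemma~\ref{l:hs}.

For the second, choose cores $O_1,\dots,O_k$ covering all of $D$ but a volume $V_0/4$,
and set
$$
3c=m^*\min\bigl\{V_0/(2k),\,(B_c/2)^d\bigr\}.
$$
Only then choose fields $\kappa_1,\dots,\kappa_k$ by Lemma~\ref{l:catalyst}, with
$\epsilon=c/4$. Let $\tilde\mu_i=\mu^{m^*+\kappa_i}_{\Lambda_h}$ and
$\cS_i=\{\overline U_{\kappa_i}\ge2c\}$. By Lemma~\ref{l:hs},
\begin{equation}\label{e:Si}
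\mu\bigl(\one_{\cS_i}(g-\tilde\mu_i(g))^2\bigr)\le e^{(A-5c/4)v}\,\cD(g).
\end{equation}

Let $\hat u_x$ be the point of $[0,1]$ closest to $\overline u_x$. Take $\delta>0$ small
compared with $V_0$ and with $c/\max_i\|\kappa_i\|_\infty$. For large $r$ we have
$h^d\sum_x|\hat u_x-\overline u_x|\le\delta$. If $\overline V>V_0$, then
$h^d\sum_{x\in\Lambda(O_i)}\hat u_x\ge V_0/(2k)$ for some $i$. For this $i$,
$\overline U_{\kappa_i}\ge3c-\delta\|\kappa_i\|_\infty\ge2c$. So the events $\cS_i$ cover
$\{\overline V>V_0\}$.

Since $D$ is full, the nonnegative variable $h^d\sum_x(1-\hat u_x)$ has mean at most
$\delta+o(1)$. It is at most $3\delta$ with probability at least $1/2$, and in that case
all the events $\cS_i$ occur. Restricting \eqref{e:Si} to their intersection gives
$$
\bigl(\tilde\mu_i(g)-\tilde\mu_1(g)\bigr)^2\le8\,e^{(A-5c/4)v}\,\cD(g).
$$
We may thus replace $\tilde\mu_i$ by $\tilde\mu_1$ in \eqref{e:Si}, at the cost of a
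constant factor, and sum over $i$. \qed

\subsection{Nucleation and growth on short time scales}\label{s:growth}
This subsection serves only Theorem~\ref{t:inf}, and the rates are attractive. As in
\cite{SS,BGW}, we let a droplet grow inside slowly expanding Wulff shapes.

Fix $B>B_0$. Take $B'>B$ so large that $\Lambda'=\Lambda(B'W)$ contains $x+\Lambda(BW)$
whenever $\|x\|_\infty\le2/h$. Here $P_t$ is the semigroup in $\Lambda'$ with minus
boundary conditions. For $b\le B'$, let $a_b$ be the field equal to $m^*$ on
$\Lambda(bW)$ and to $-\infty$ elsewhere. Write $\mu_b=\mu^{a_b}_{\Lambda'}$ and
$\cP_b=\{V_{\Lambda(bW)}>B_c^d\}$.

\begin{lmm}\label{l:grow}
Let $b\in(B_c,B')$, $\epsilon>0$ and $t=e^{\epsilon v}$. There is $c>0$ such that, for
all increasing $f$ with values in $[0,1]$,
$$
\mu_bP_tf\ge\mu_b(\cP_b)\bigl(P_tf(+)-e^{-cv}\bigr).
$$
\end{lmm}

\noindent{\bf Proof:}
We use sweeps in $\Lambda'$, with $\sqrt\delta$ small compared with $\epsilon$ and with
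$A-\phi(b)$. Choose $b=b_0<\dots<b_k=B'$ with $b_j^d-b_{j-1}^d\le m^*\delta$. Put
$K_j=K_{a_{b_j}}$ and $\pi_j=\mu_{b_j}(\cdot\,|\,\cP_{b_j})$.

Let $E$ be one of the block updates in $K_j$, and $\cP=\cP_{b_j}$. By \eqref{e:paths} in
$\Lambda(b_jW)$ and Lemma~\ref{l:radial},
$$
\|\pi_jE-\pi_j\|=\frac{\mu_{b_j}\bigl((\one_\cP-E\one_\cP)^2\bigr)}{\mu_{b_j}(\cP)}
\le e^{(C\sqrt\delta-A+\phi(b_j)+o(1))v}.
$$
As $\phi(b_j)\le\phi(b)$, we get $\|\pi_jK_j^i-\pi_j\|\le e^{-cv}$ for all $i\le n$.

The function $\phi$ is strictly decreasing beyond $B_c$. By Lemma~\ref{l:radial} again,
under $\pi_j$ the variable $V_{\Lambda(b_jW)}$ concentrates at $b_j^d$, with
exponentially small tails. Let $V_j$ be the corresponding limit of $V=V_{\Lambda'}$, so
that $V_j-V_{j-1}\le\delta$. Since $\pi_{j-1}K_j^i\succeq\pi_{j-1}K_{j-1}^i$, we have
$\pi_{j-1}K_j^i(V<V_{j-1}-\delta)\le e^{-cv}$ for $i\le n$.

After any sweep $K_j$, the spins outside $\Lambda(b_jW)$ are minus. Those inside, except
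for $O(v)$ grid sites, have been drawn from a Gibbs measure on a regular set. By
\eqref{e:range}, $\{V>V_j+\delta\}$ is then negligible. Lemma~\ref{l:couple} gives
$\|\pi_{j-1}K_j^n-K_j^n(+,\cdot)\|\le e^{-cv}$. Moreover $K_j^n(+,\cdot)$ dominates
$\pi_jK_j^n$, which is within $e^{-cv}$ of $\pi_j$. By induction on $j$, with a smaller
$c$,
$$
\mu_bK_1^n\cdots K_k^nf\ge\mu_b(\cP_b)\,\pi_0K_1^n\cdots K_k^nf
\ge\mu_b(\cP_b)\bigl(K_k^nf(+)-e^{-cv}\bigr).
$$

In the two extreme terms, each $K_j$ acts on configurations that are minus outside
$\Lambda(b_jW)$. These terms are therefore averages of products of at most $3kn$ updates
$E^{m^*}_\Delta$. By \eqref{e:paths}, replacing $E^{m^*}_\Delta$ by $P^\Delta_s$ with
$s=e^{\epsilon v/2}$ causes an error that is doubly exponentially small in $v$. The total
error is much smaller than $\mu_b(\cP_b)e^{-cv}$, and $3kns\le t$. With respect to
$\mu_{B'}$, the measure $\mu_b$ has a decreasing density, and the point mass at $+$ has an
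increasing one. Lemma~\ref{l:censor}, applied on both sides, ends the proof. \qed

\begin{lmm}\label{l:seed}
Let $\epsilon>0$ and $t=e^{\epsilon v}$. Let $F(\sigma)$ be the probability that, in the
basic coupling in $\Lambda'$, the processes started from $\sigma$ and from $+$ agree at
time $t$. Then $\mu_B(F)\to1$, and for each fixed $\eta\in(0,1)$,
$$
P_{2t}\bigl(-,\{F\ge1-\eta\}\bigr)\ge\tfrac14e^{-Av}.
$$
\end{lmm}

\noindent{\bf Proof:}
Let $f$ be the fraction of plus spins in $\Lambda'$. Then
$1-\mu_B(F)\le|\Lambda'|(P_tf(+)-\mu_BP_tf)$. This tends to zero by Lemma~\ref{l:grow},
because $\mu_B(\cP_B)\ge1-e^{-cv}$.

Given a small $\delta$, choose $b'<B_c<b<B_0$ with $\phi(b')<\phi(b)$ and
$b^d-b'^d\le\delta$. We build a $\delta$-chain in $\Lambda(bW)$ through the field $m^*$;
all the laws of large numbers come from Lemma~\ref{l:radial}. Below $m^*$ we use the
fields $a_s$, for $s$ in a fine subdivision of $(0,b]$. For these,
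$V_{\Lambda(sW)}\to0$, since $\phi>0$ on $(0,b]$. Above $m^*$ we use the fields
$m^*+M\one_{\Lambda(sW)}$, for $s$ in a fine finite subdivision of $(0,b']$ and then for
$s=b$. We take $M>w_\beta/s$ for all these values of $s$. The free energy
$s'\mapsto\phi(s')-M(s'\wedge s)^d$ then has its only minimum on $[0,b]$ at $s'=s$, so
$V_{\Lambda(bW)}\to s^d$. We finish by freezing plus spins, as in
Corollary~\ref{c:full}.

By Proposition~\ref{p:chain}, for small $\delta$ the dynamics in $\Lambda(bW)$ has
spectral gap at least $e^{-\epsilon v/2}$. From any initial state, its law at time $t$ is
then at least $\mu_b/2$. It is dominated by the dynamics in $\Lambda'$. The function $F$
is increasing, so Lemma~\ref{l:grow} applies to $f=\one\{F\ge1-\eta\}$ and yields
$$
P_{2t}f(-)\ge\tfrac12\mu_bP_tf\ge\tfrac12\mu_b(\cP_b)\bigl(P_tf(+)-e^{-cv}\bigr).
$$
Finally, $P_tf(+)\ge\mu_{B'}(f)\ge\mu_B(f)\to1$, and
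$\mu_b(\cP_b)=e^{-(\phi(b)+o(1))v}\ge e^{-Av}$. \qed

\section{Proof of the main results}\label{s:proofs}

\subsection{Proof of Theorem~\ref{t:box}}
By Lemmas \ref{l:reduce} and \ref{l:exit}, only the bounds on $\gamma$ and $\gamma_2$
remain. Given $f:\Omega_{\Lambda_h}\to\R$, let $g=\overline f$, for a large fixed $r$. By
\eqref{e:paths},
$$
\mu\bigl((f-g)^2\bigr)\le C_r\cD(f),\qquad
\cD(g)\le2\cD(f)+C|\Lambda_h|\,\mu\bigl((f-g)^2\bigr)\le e^{o(v)}\cD(f).
$$
The Dirichlet form of $X$ is at least $w_{\min}\cD/2$. The first part of
Lemma~\ref{l:stable} gives $\Var_\mu(f)\le e^{(A+4\epsilon+o(1))v}\cD(f)$ for every
$\epsilon>0$. Hence $\gamma\ge e^{-(A+o(1))v}$.

Take $V_0$ and $\tilde\mu_0$ from Lemma~\ref{l:meta}, and then $c<A/2$ and $\tilde\mu_1$
from Lemma~\ref{l:stable}. The conditions
$\tilde\mu_0(\overline f)=\tilde\mu_1(\overline f)=0$ define a subspace of codimension at
most two. On it, adding the two lemmas gives $\mu(f^2)\le e^{(A-c+o(1))v}\cD(f)$. By the
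min-max principle, $\gamma_2\ge e^{-(A-c/2)v}$. So $(\mathcal H)$ holds. \qed

\subsection{Proof of Theorem~\ref{t:inf}}
In a fixed cube, the dynamics has a spectral gap bounded below uniformly in $h$. We
compare $X_\infty$ with such dynamics, under minus and plus boundary conditions. This shows
that, for $\lambda>0$, every weak limit point of the law of $X_\infty(e^{\lambda v})$ lies
stochastically between $\mu_-$ and $\mu_+$. It is also translation invariant. Two ordered
measures with the same one-site marginals are equal, so it suffices to find the limit of
$$
m(t)=\Eb\bigl[X_\infty(t)(0)\bigr]
$$
at $t=e^{\lambda v}$. By attractiveness, $m(t)$ is nondecreasing in $t$.

\medskip\noindent{\it The case $\lambda<A/(d+1)$.}
Choose $\lambda<\lambda'<A/(d+1)$, and let $\T$ have side $\lceil e^{\lambda'v}\rceil$.
Drive the dynamics on $\T$ and on $\Z^d$ with the same clocks, both from the all minus
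configuration. A disagreement at the origin at time $t=e^{\lambda v}$ requires a
self-avoiding path of length $k=\lfloor e^{\lambda'v}/3\rfloor$, ending at the origin,
along which clocks ring in order before time $t$. This has probability at most
$(Ct)^k/k!$, which tends to zero. By attractiveness and Corollary~\ref{c:torus},
$$
m(t)\le\pi P^\T_t(\sigma(0))+o(1)
\le-m^*+Ce^{(\lambda+d\lambda'-A+\epsilon)v}+o(1).
$$
The exponent is negative for small $\epsilon$, as required.

\medskip\noindent{\it The case $\lambda>A/(d+1)$.}
We use the notation of Section~\ref{s:growth}. Choose $\epsilon>0$ and $\lambda'$ with
$A/(d+1)<\lambda'<\lambda-\epsilon$. Put $N=\lfloor e^{\lambda'v}\rfloor$ and
$s=2e^{\epsilon v}$, and fix $\eta\in(0,1)$. The {\it cell} $(x,k)$ is the space-time set
$(x+\Lambda')\times((k-1)s,ks]$. Its clocks drive a dynamics in $x+\Lambda'$ with minus
boundary conditions. Let $Z_{x,k}$ be the final state of this dynamics when it starts from
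$+$, extended by minus spins. The law of $Z_{x,k}$ dominates the translate of $\mu_{B'}$ by
$x$. Call the cell {\it occupied} if $X_\infty(ks)\ge Z_{x,k}$.

For $\|x-x'\|_\infty\le2/h$, say that the arrow from $(x,k)$ to $(x',k+1)$ is {\it open} if
the dynamics of the second cell, started from the restriction of $Z_{x,k}$, ends in
$Z_{x',k+1}$. By monotonicity, occupation propagates along open arrows. The law of $Z_{x,k}$
dominates the translate of $\mu_B$ by $x'$. So each arrow is open with probability at least
$\mu_B(F)$, which tends to one by Lemma~\ref{l:seed}.

Take $ch^dN^{d+1}$ disjoint cells $(x,k)$ with $\|x\|_\infty\le N$ and $k\le N$ even. Call
one of them {\it successful} if its dynamics, started from $-$, ends in the translate of
$\{F\ge1-\eta\}$. These events are independent and have probability at least $e^{-Av}/4$.
Since $(d+1)\lambda'>A$, there is a successful cell with probability tending to one. Let
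$(z,k)$ be one with the smallest $k$, chosen by a fixed rule, and condition on the clocks up
to time $ks$. The later clocks keep their law, and $(z,k+1)$ is occupied with conditional
probability at least $1-\eta$.

We carry this droplet to the origin by a comparison with oriented percolation, using the
contour argument of \cite{Dur}. Let $n=2N-k/2\ge N$. To $(i,j)\in\{0,\dots,n\}^2$ associate
the cell $(x_{ij},k+1+i+j)$, where
$$
x_{ij}=\Bigl\lfloor\Bigl(1-\frac{i+j}{2n}\Bigr)z\Bigr\rfloor+(i-j)\lfloor1/h\rfloor e_1,
$$
with integer parts taken coordinatewise. The corners $(0,0)$ and $(n,n)$ correspond to
$(z,k+1)$ and $(0,4N+1)$. The edges of the square, oriented upwards or to the right,
correspond to arrows. The state of an arrow depends on the clocks of two cells, and each of
our cells meets a bounded number of the others. Hence any $l$ arrows include $l/C$ mutually
independent ones.

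Suppose that no open oriented path joins $(0,0)$ to $(n,n)$. The boundary of the set of
vertices reachable from $(0,0)$ then contains a self-avoiding dual path from the left or top
side of the square to the bottom or right side. Each of its rightward or downward steps
crosses a closed arrow. These make up at least half of its steps, since $i-j$ is negative at
its start and positive at its end. There are at most $2l3^l$ such paths of length $l$. The
probability of this event is thus at most
$$
\sum_{l\ge1}2l\,3^l\bigl(1-\mu_B(F)\bigr)^{l/(2C)},
$$
which tends to zero.

So $(0,4N+1)$ is occupied with probability at least $1-\eta-o(1)$. Since $B'W$ is full for
$m^*$,
$$
\Eb\bigl[V_{\Lambda'}\bigl(X_\infty((4N+1)s)\bigr)\bigr]
\ge\mu_{B'}(V_{\Lambda'})-C\eta-o(1)=B'^d-C\eta-o(1).
$$
By translation invariance, $m((4N+1)s)\ge m^*-C\eta-o(1)$. As $(4N+1)s\le e^{\lambda v}$ and
$\eta$ is arbitrary, $m(e^{\lambda v})\to m^*$. \qed

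\end{document}
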